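\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\title[Sandpile Avalanches in the Plane]{Collisions in Spanning Trees and the Finiteness\\ of Sandpile Avalanches in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
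We prove that adding a grain to the stationary Abelian sandpile on $\Z^2$ causes only finitely many topplings almost surely. The same holds on every doubly periodic plane graph and on the supercritical percolation cluster in $\Z^2$. We reduce the problem to a question about collisions in the uniform spanning tree, which we answer using the last-collision method of Hutchcroft and Peres.
\end{abstract}

\maketitle

\section{Introduction}

Fix a vertex $o$ in an infinite graph $G$ that is connected and locally finite. In the \textbf{Abelian sandpile}, each vertex holds some number of grains, and a vertex holding at least as many grains as its degree may \textbf{topple} by sending one grain along each of its edges. Sample a configuration from the stationary sandpile measure $\nu$ (see Section~\ref{S:Definitions}) and add a grain at $o$. The \textbf{avalanche} $\Av$ is the set of vertices that topple as a result. We say that $G$ has the \textbf{finite avalanche property} if $\Av$ is finite almost surely (a.s.).

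Dhar \cite{Dhar90} showed that the expected number of topplings at a vertex is given by the Green function. J\'arai and Redig \cite{JR08} proved that $\Z^d$ has the finite avalanche property for $d\geq3$, and Hutchcroft \cite{Hut20} determined the avalanche exponents in high dimensions. On a recurrent graph the Green function is infinite, and avalanches can be infinite too, as they are on $\Z$. For $\Z^2$, the original setting of Bak, Tang and Wiesenfeld \cite{BTW87}, Bhupatiraju, Hanson and J\'arai \cite{BHJ17} proved that $\nu(x\in\Av)\geq|x|^{-3/4+o(1)}$ and that the last $k$ waves of an avalanche have an infinite-volume limit for each $k$. They left the finite avalanche property open; see also \cite{Jar18}. To our knowledge, it was not even known that $\nu(x\in \Av)$ tends to zero as $|x|\to\infty$.

A similar gap between expected and almost sure behaviour arises for collisions of random walks. On a recurrent graph of bounded degree, two independent walks have infinitely many collisions in expectation, but Krishnapur and Peres \cite{KP04} showed that the actual number can be finite. Hutchcroft and Peres \cite{HP15} ruled this out in reversible random graphs by moving the root to the last collision. Since there is at most one last collision, the probability of being last, weighted by the expected number of earlier collisions, must be bounded.

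In this paper we use their idea to prove that avalanches in the plane are finite. Write $B(z,r)$ for the open Euclidean disc. We call $G$ a \textbf{Euclidean plane graph} if it is drawn in $\R^2$ with non-crossing straight edges and there is a constant $A$ such that the following hold.
\begin{itemize}\itemsep.4em
\item[(E1)] Edges have length at most $1$, and every disc of radius $1$ contains at most $A$ vertices.
\item[(E2)] For each $\varepsilon>0$ and all sufficiently large $n$, if $z$ is a vertex with $|z|\leq n$ and $r\in[n^\varepsilon,n]$ is a power of $2$, then the annulus $B(z,2r)\setminus B(z,r)$ contains at least $r/A$ edge-disjoint cycles surrounding $z$.
\end{itemize}

\begin{theorem}\label{T:Main}
Every Euclidean plane graph has the finite avalanche property. Moreover, there is a constant $C=C(G,o)$ such that
\[ \nu(x\in\Av)\leq \frac{C}{\log|x-o|}\qquad\text{whenever }|x-o|\geq2.\]
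\end{theorem}

\begin{corollary}\label{C:examples}
The following graphs have the finite avalanche property.
\vspace{0.4em}
\begin{enumerate}\itemsep.5em
\item The square lattice $\Z^2$, and every other connected doubly periodic plane graph with straight edges.
\item The graph of any Penrose rhombus tiling.
\item Almost surely, the infinite cluster of Bernoulli bond percolation in $\Z^2$ with $p>1/2$.
\end{enumerate}
\end{corollary}

The proof has two parts. Ivashkevich, Ktitarev and Priezzhev \cite{IKP94} decomposed avalanches into waves and encoded each wave by a spanning forest with two components. We refine their encoding to show that a wave containing $x$ is followed by another one containing $x$, unless the path from $o$ to $x$ in the forest \emph{collides} with the boundary of the wave. This part holds on every graph. It exploits the freedom in the burning bijection of Majumdar and Dhar \cite{MD92}, as do \cite{JW14,BHJ17}.

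The expected number of collisions is about one, so a first moment bound gives nothing. In the second part we adapt \cite{HP15} to show that collisions come in large groups, and hence that it is rare to have any. This is a quantitative relative of Schramm's theorem \cite{Sch00} that the branches of the uniform spanning tree and of its dual do not touch in the scaling limit.

In Section~\ref{S:Extensions} we bound the radius of the avalanche and the number of waves in $\Z^2$, give a collision criterion for general recurrent reversible random graphs, and treat the addition of several grains.

\begin{remark}\label{R:trees}
Recurrence and reversibility are not enough for the finite avalanche property. On a one-ended tree, such as the uniform spanning tree of $\Z^2$, the measure $\nu$ is concentrated on the configuration with $\deg(v)-1$ grains at each vertex $v$, and every avalanche covers the whole tree. Thus some hypothesis such as (E2) is needed.
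\end{remark}

\subsection{Definitions}\label{S:Definitions}
We refer to \cite{Jar18} for background on sandpiles and to \cite{LP16} for background on spanning trees. Graphs may have multiple edges but have no loops. We write $\deg_S(v)$ for the number of edges from $v$ to a set $S$, and $G[S]$ for the subgraph induced by $S$.

Let $H$ be a finite graph with a distinguished vertex, the \textbf{sink}, which never topples. A configuration $\eta$ assigns a number of grains to every other vertex. It is \textbf{stable} if $\eta(v)<\deg(v)$ for all $v$. It is \textbf{allowed} if every nonempty set $S$ of non-sink vertices contains some $v$ with $\eta(v)\geq\deg_S(v)$. We use the following classical facts \cite{Dhar90,MD92}.
\begin{itemize}\itemsep.3em
\item[(S1)] The number of stable allowed configurations equals the number $\tau(H)$ of spanning trees of $H$. (Both are zero if $H$ is disconnected.)
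\item[(S2)] Adding grains and toppling unstable vertices preserve the property of being allowed. If $H$ is connected, every configuration stabilizes, and the number of topplings at each vertex does not depend on their order.
\item[(S3)] If $H$ is connected, its reduced Laplacian $\Delta$ is invertible, and each class of configurations modulo integer combinations of the rows of $\Delta$ contains exactly one stable allowed configuration.
\end{itemize}

For a finite set $V$ of vertices of $G$, let $G_V$ be obtained by identifying the complement of $V$ to a sink $s$. Let $\nu_V$ be the uniform measure on stable allowed configurations of $G_V$. By (S2) and (S3), it is invariant under adding a grain and stabilizing. We let $\nu$ be any weak limit of $\nu_V$ along a sequence of sets increasing to $G$, and all limits in $V$ are taken along this sequence. For the graphs we consider, the limit is in fact unique \cite{AJ04,JW14}. In $G$ itself, $\Av$ is the set of vertices that topple in some finite legal sequence of topplings after the grain is added. If $\Av$ is finite, then so is the total number of topplings.

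The \textbf{uniform spanning tree} (UST) of $G_V$ can be sampled by \textbf{Wilson's algorithm} \cite{Wil96}: start with the tree $\{s\}$, go through the vertices in any order, and from each of them attach the loop-erasure of a random walk stopped when it hits the current tree. The \textbf{past} of an edge $e$ of the tree $T$ is the component of $T\setminus\{e\}$ that does not contain $s$. If $G$ is recurrent, the UST of $G_V$ converges weakly to a spanning tree of $G$, called the UST of $G$ \cite{BLPS01}. It is \textbf{one-ended} if it contains no bi-infinite simple path.

\section{Proof of Theorem~\ref{T:Main}}

\subsection{Waves and collisions}
In this subsection $G$ is arbitrary. Fix a finite set $V\ni o$ and write $\tau=\tau(G_V)$. For $S\subseteq V$, let $S^\circ$ be the set of vertices of $S$ all of whose neighbours in $G$ lie in $S$.

A \textbf{two-forest} is a spanning forest $F$ of $G_V$ with exactly two components, one containing $o$ and the other containing $s$. Let $W=W(F)$ be the vertex set of the component of $o$. The \textbf{core} $K=K(F)$ is the set of $v\in W$ such that the path from $o$ to $v$ in $F$ is contained in $W^\circ$. Let $\m$ be the measure giving mass $1/\tau$ to each two-forest.

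We now recall the decomposition into waves. Call a configuration $\xi$ \textbf{intermediate} if it is allowed, has $\xi(o)=\deg(o)$, and is stable at every other vertex. Topple $o$ once, and then topple other vertices for as long as possible. No vertex topples twice, since the first to do so would have received at most one grain along each edge. The set $W(\xi)$ of vertices that topple is the \textbf{wave}. It is obtained from $S=\{o\}$ by repeatedly adjoining a vertex $v\in V\setminus S$ for which
\begin{equation}\label{eq:burn}
\xi(v)+\deg_S(v)\geq\deg(v).
\end{equation}
The resulting configuration $\xi^+$ agrees with $\xi$ on $W(\xi)^\circ$. It is intermediate if $o\in W(\xi)^\circ$, and stable otherwise. In the first case, define $K(\xi)$ by the same procedure as $W(\xi)$, except that only vertices of $W(\xi)^\circ$ may be adjoined. Then $K(\xi)\subseteq W(\xi^+)$. In the second case, set $K(\xi)=\emptyset$.

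Let $\eta$ have law $\nu_V$. If the added grain makes $o$ unstable, the avalanche passes through intermediate configurations $\xi_1=\eta+\delta_o$, $\xi_2=\xi_1^+$, and so on until it stops. Write $W_k=W(\xi_k)$ and $K_k=K(\xi_k)$. Then $\Av$ is the union of the waves, and
\begin{equation}\label{eq:core}
K_k\subseteq W_{k+1},
\end{equation}
where the right-hand side is read as $\emptyset$ if $W_k$ is the last wave.

\begin{lemma}\label{L:waves}
Let $\mathcal A$ be any collection of pairs of subsets of $V$. The expected number of waves with $(W_k,K_k)\in\mathcal A$ is at most $\m\big((W,K)\in\mathcal A\big)$.
\end{lemma}

\begin{proof}
By (S3), $\xi_k$ determines $\eta$, and the intermediate configurations of a single avalanche are distinct. It therefore suffices to fix sets $W$ and $K$ and to show that the number of intermediate $\xi$ with $W(\xi)=W$ and $K(\xi)=K$ is at most the number of two-forests with the same $W$ and $K$.

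Suppose that a set $S$ is built from $\{o\}$ by the rule \eqref{eq:burn}, and put
\[ \xi^S(v)=\xi(v)-\deg(v)+\deg_S(v),\qquad v\in S\setminus\{o\}.\]
Then $\xi^S$ is a stable allowed configuration on $G[S]$ with sink $o$. Indeed, if $S'\subseteq S\setminus\{o\}$ is nonempty and $v$ is the first of its vertices to be adjoined, then $\xi(v)+\deg_{S\setminus S'}(v)\geq\deg(v)$, which says that $\xi^S(v)\geq\deg_{S'}(v)$.

Outside $W$ we have $\xi(v)<\deg(v)-\deg_W(v)$, so $\xi$ restricts to a stable allowed configuration on the graph $G_V\setminus W$. If $o\notin W^\circ$, then (S1) bounds the number of choices for $\xi$ by $\tau(G[W])\,\tau(G_V\setminus W)$, as required.

Now suppose that $o\in W^\circ$, and let $U=W\setminus K$. Form a graph $H$ from $G[W]$ by deleting the edges between $K$ and $U\cap W^\circ$ and then identifying $K$ to a sink. If $v\in U\cap W^\circ$, then $v$ was not adjoined to $K$, so
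\[\xi^W(v)=\xi(v)<\deg(v)-\deg_K(v)=\deg_U(v),\]
which is the degree of $v$ in $H$. The other vertices of $U$ have the same degree in $H$ as in $G[W]$. Thus $\xi^W$ restricts to a stable allowed configuration on $H$. Since $\xi$ is determined by $\xi^K$, $\xi^W|_U$ and $\xi|_{V\setminus W}$, the number of choices for $\xi$ is at most
\[ \tau(G[K])\,\tau(H)\,\tau(G_V\setminus W).\]
The union of spanning trees of these three graphs is a two-forest in which the component of $o$ is $W$. In this forest $K\subseteq W^\circ$ is connected and every edge leaving $K$ ends outside $W^\circ$, so its core is $K$.
\end{proof}

Fix $x\in V\setminus\{o\}$. If $F$ is a two-forest with $x\in W$, let $\gamma$ be the path from $o$ to $x$ in $F$. A \textbf{collision} of $F$ is an oriented edge $e=(z,y)$ of $G_V$ with $z\in\gamma$ and $y\notin W$. Let $N=N(F)$ be the number of collisions, with $N=0$ if $x\notin W$. Thus $x\in W\setminus K$ if and only if $N\geq1$. By \eqref{eq:core}, the last wave containing $x$ has $x\in W_k\setminus K_k$, so Lemma~\ref{L:waves} gives
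\begin{equation}\label{eq:topple}
\nu_V(x\in\Av)\leq\m(N\geq1).
\end{equation}

Let $T$ be the UST of $G_V$, with law $\P$, and let $z$ be the vertex at which the paths from $o$ and from $x$ to $s$ first meet. If $z\neq s$, let $e=(z,y)$ be the next edge on these paths and put $F=T\setminus\{e\}$. This is a bijection from the spanning trees with $z\neq s$ to the pairs consisting of a two-forest and one of its collisions. Hence, for every function $g$,
\begin{equation}\label{eq:MT}
\int\sum_{e\text{ a collision of }F}g(F,e)\,\mathrm{d}\m(F)=\E\big[g(F,e);\,z\neq s\big].
\end{equation}
This identity lets us move the root from one collision to another, and takes the place of the Mass-Transport Principle in \cite{HP15}. In particular,
\begin{equation}\label{eq:moments}
\int N\,\mathrm{d}\m\leq1\qquad\text{and}\qquad \m(N\geq1)=\E[1/N;\,z\neq s].
\end{equation}

\begin{lemma}\label{L:reduction}
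Suppose that $G$ is recurrent and that its UST is one-ended a.s. For every $x\neq o$, both $\nu(x\in\Av)$ and $\nu(|\Av|=\infty)$ are at most $\limsup_V\m(N\geq1)$.
\end{lemma}

\begin{proof}
The event $\{x\in\Av\}$ is a union of cylinder events, each of which forces $x$ to topple in $G_V$ for all large $V$. The first bound therefore follows from \eqref{eq:topple}.

Fix a path $\pi$ from $o$ to $x$ in $G$ and a finite set $S$, and let $V$ be large. If $x\notin\Av$ and $\Av\not\subseteq S$, then some wave omits $x$ and is not contained in $S$. For a two-forest with $x\notin W$, adding the first edge of $\pi$ that leaves $W$ produces a spanning tree in which the past of that edge is $W$. By Lemma~\ref{L:waves},
\begin{equation}\label{eq:radius}
\nu_V(\Av\not\subseteq S)\leq\m(N\geq1)+\sum_{f\in\pi}\P\big(f\in T\text{ and its past is not contained in }S\big).
\end{equation}
Each event in the sum implies that $f$ lies on a simple path in $T$ with both ends outside $S$. This is a cylinder event, as is $\{\Av\not\subseteq S\}$. Take the limit in $V$ and then let $S$ increase to $G$. The sum tends to zero by one-endedness.
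\end{proof}

\subsection{An electrical estimate}
From now on $G$ is a Euclidean plane graph and $o$ is the origin of $\R^2$. Constants $c,C>0$ may change from line to line. Call an annulus $B(z,2r)\setminus B(z,r)$, with $r\geq1$ a power of $2$, \textbf{good} if it contains the cycles required by (E2). By (E1) it contains $O(r^2)$ edges, so the Cauchy--Schwarz inequality shows that these cycles satisfy
\begin{equation}\label{eq:cycles}
\sum_{\sigma}\frac1{|\sigma|}\geq c.
\end{equation}

Condition (E1) implies that $G$ is recurrent. By (E2) its faces are bounded, and by \eqref{eq:cycles} and the Nash-Williams criterion its planar dual is recurrent. The duals of the edges missing from the UST of $G$ form the UST of the dual graph \cite[\S12]{BLPS01}, which is connected. Hence the UST of $G$ is one-ended a.s., and Lemma~\ref{L:reduction} applies.

For functions $g$ and $\varphi$ with $|g|\leq1$, every edge $vw$ satisfies
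\begin{equation}\label{eq:cutoff}
\nabla g\,\nabla(\varphi^2g)\geq\frac{\varphi(v)^2+\varphi(w)^2}{4}\,(\nabla g)^2-2(\nabla\varphi)^2,
\end{equation}
where $\nabla g=g(v)-g(w)$. This follows from the product rule and the inequality of arithmetic and geometric means. We first use it to prove a standard estimate of Beurling type.

\begin{lemma}\label{L:Beurling}
There are constants $a,C>0$ depending only on $A$ with the following property. Let $1\leq r\leq R$, and suppose that all the dyadic annuli around $z$ that lie in $B(z,R)\setminus B(z,r)$ are good. Let $Y$ be a connected subgraph meeting both $B(z,r)$ and the complement of $B(z,R)$. Then a random walk started in one of these two regions reaches the other strictly before hitting $Y$ with probability at most $C(r/R)^a$.
\end{lemma}

\begin{proof}
By the strong Markov property, it suffices to bound the probability by $1/2$ when $R=Mr$ for a large constant $M$. Let $Z$ be the target region and let $g(v)$ be the probability of reaching $Z$ strictly before $Y$ from $v$. Suppose that $g(v)=t>0$ at the starting vertex. By optional stopping, there is a path from $v$ to $Z$ on which $g\geq t$. Each cycle $\sigma$ surrounding $z$ between the two regions meets this path and also meets $Y$, where $g=0$. Hence $\sum_\sigma(\nabla g)^2\geq t^2/|\sigma|$. By \eqref{eq:cycles}, the sum of $(\nabla g)^2$ over the edges in $B(z,R/4)\setminus B(z,4r)$ is at least $ct^2(\log_2 M-6)$.

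Let $\varphi$ be the radial function that equals $1$ on this annulus, vanishes on $B(z,2r)$ and outside $B(z,R/2)$, and is linear in between. By (E1), $\sum(\nabla\varphi)^2\leq C$. At each vertex outside $Z$, the function $g$ is either zero or harmonic, so $\sum\nabla g\,\nabla(\varphi^2g)=0$. Summing \eqref{eq:cutoff} gives $t^2(\log_2 M-6)\leq C$, and so $t\leq1/2$ if $M$ is large.
\end{proof}

\subsection{The first collision}

\begin{proposition}\label{P:collisions}
If $|x|$ is sufficiently large and $V$ contains every vertex of $B(o,2|x|^2)$, then $\m(N\geq1)\leq C/\log|x|$.
\end{proposition}

\begin{proof}
Put $R=|x|^{1/2}$ and $r=R^{a/(a+4)}$, so that $(r/R)^a=r^{-4}$. By (E2), all the dyadic annuli with centre in $B(o,2|x|^2)$ and inner radius between $r^{1/2}$ and $2|x|^2$ are good. We will use no others.

Let $Y$ be the union of the paths from $o$ and $x$ to $s$ in $T$. It consists of three arms emanating from $z$: the two halves of $\gamma$, and the path $\beta$ from $z$ to $s$. Given $Y$, the rest of $T$ is generated by Wilson's algorithm rooted at $Y$. Consider the event
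\[ \cG=\big\{z\neq s,\ |z|<|x|^2,\ |z|\geq2R,\ |z-x|\geq2R\big\},\]
which is determined by $Y$. If Wilson's algorithm is started from $o$ and then $x$, the vertex $z$ is the point at which a walk from $x$ hits a path from $o$ to $s$. The same is true with $o$ and $x$ exchanged. Lemma~\ref{L:Beurling} therefore gives
\begin{equation}\label{eq:good}
\P(\cG^c)\leq C|x|^{-a/2}.
\end{equation}

\medskip\noindent\emph{Step 1: leading collisions.}
For a collision $e=(z,y)$ of a two-forest $F$, let $\beta_e$ be the path in $F$ from $y$ to $s$, which we regard as being entered through $e$. At each vertex $w\neq s$ of the component of $s$, order the edges clockwise, starting from the one that leads towards $s$. Order the edges at $s$ arbitrarily. Write $e'\prec e$ if, at the first common vertex of $\beta_{e'}$ and $\beta_e$, the first path enters by an earlier edge than the second. This is a lexicographic order, so it is a total order on the collisions. If the common vertex is not $s$, then $e'\prec e$ means that $\beta_{e'}$ joins $\beta_e$ from the right.

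Call $e=(z,y)$ \textbf{leading} if no collision $e'=(z',y')\prec e$ has $z'\in B(z,2r)$. Let $N_r(F,e)$ be the number of collisions $(z',y')$ with $z'\in B(z,r)$. A two-forest with $N\geq1$ has at least one leading collision. The discs $B(z,r)$ belonging to distinct leading collisions are disjoint, so the sum of $N_r$ over the leading collisions is at most $N$. Let $\cL$ be the event that $z\neq s$ and the collision $e$ determined by $T$ is leading. By \eqref{eq:MT} and \eqref{eq:moments},
\begin{equation}\label{eq:leading}
\m(N\geq1)\leq\P(\cL)\qquad\text{and}\qquad\E[\one_{\cL}N_r]\leq1.
\end{equation}

\medskip\noindent\emph{Step 2: nearby collisions merge quickly.}
Call a collision $e'=(z',y')\neq e$ with $z'\in B(z,2r)$ \textbf{close} if both $\beta_e$ and $\beta_{e'}$ stay in $B(z,R/2)$ up to and including their first common vertex. Otherwise call it \textbf{stray}, and let $Z$ be the number of stray collisions. We claim that
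\begin{equation}\label{eq:stray}
\E[Z;\cG]\leq Cr^{-2}.
\end{equation}

Condition on $Y$, and suppose only that $z\neq s$ and $|z|<|x|^2+2r$. Start an independent walk from each of the $O(r^2)$ vertices of $B(z,3r)$, and use these walks first in Wilson's algorithm. Say that a walk \textbf{escapes} if it leaves $B(z,R/4)$ strictly before hitting $Y$. By Lemma~\ref{L:Beurling},
\begin{equation}\label{eq:escape}
\E[\text{number of walks that escape}\mid Y]\leq Cr^2(r/R)^a=Cr^{-2}.
\end{equation}
The branch of $T$ from any one vertex to $Y$ has the law of the loop-erasure of its walk. So \eqref{eq:escape} also bounds the expected number of vertices of $B(z,3r)$ whose branch leaves $B(z,R/4)$ before hitting $Y$.

Since degrees are bounded, this takes care of the stray collisions for which $\beta_{e'}$ leaves $B(z,R/2)$. For the remaining ones, it is $\beta_e$ that leaves. Use \eqref{eq:MT} to write their expected number as an integral of a sum over pairs $(e,e')$, and use it again with $e'$ as the root. In the tree $F\cup\{e'\}$ the meeting vertex is $z'$, and $|z'|<|x|^2+2r$. Moreover, $y\in B(z',3r)$, and the branch from $y$ leaves $B(z',R/4)$ before hitting $\gamma\cup\beta_{e'}$. The same bound therefore applies, which proves \eqref{eq:stray}.

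\medskip\noindent\emph{Step 3: the two sides of $\beta$ are almost independent.}
Suppose that $\cG$ holds. Stop each of the three arms of $Y$ when it first meets the circle $\partial B(z,R)$. The stopped arms cut $B(z,R)$ into three Jordan domains. Let $D^+$ and $D^-$ be those to the left and to the right of $\beta$, respectively. Each of them is bounded by an initial segment of $\beta$, an initial segment of one half of $\gamma$, and an arc of the circle. We say that an edge lies in a domain if its interior does.

If $e'$ is close, then $e'$ and the part of $\beta_{e'}$ before it meets $\beta$ lie in a single domain. This domain is $D^-$ if $e'\prec e$, and $D^+$ otherwise. Let $N^+$ be the number of close collisions in $D^+$ with $z'\in B(z,r)$, and let $\cR$ be the event that there is no close collision in $D^-$. On $\cG$ we have
\[ \cR\cap\{Z=0\}\subseteq\cL\subseteq\cR\qquad\text{and}\qquad N^+\leq N_r\leq Cr^2.\]
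Thus \eqref{eq:leading} and \eqref{eq:stray} give
\begin{equation}\label{eq:upper}
\E[\one_{\cR}N^+;\cG]\leq1+Cr^2\,\E[Z;\cG]\leq C.
\end{equation}

Let $\cS$ be the event that none of the walks of Step 2 escapes. On $\cS$, each walk stays in one of the three domains until it hits $Y$, and so it does not meet the branches grown in the other two. Hence, on $\cS$, the variable $N^+$ agrees with a function of $Y$ and the walks started in $D^+$, while $\one_\cR$ agrees with a function of $Y$ and the walks started in $D^-$. These functions can be taken to have values in $[0,Cr^2]$ and $\{0,1\}$ respectively, and they are independent given $Y$. By \eqref{eq:escape}, on $\cG$,
\begin{equation}\label{eq:independent}
\P(\cR\mid Y)\,\E[N^+\mid Y]\leq\E[\one_\cR N^+\mid Y]+Cr^2\,\P(\cS^c\mid Y)\leq\E[\one_\cR N^+\mid Y]+C.
\end{equation}

\medskip\noindent\emph{Step 4: many collisions are expected on the left.}
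Continue to assume $\cG$. Let $h(v)$ be the probability that a walk on $G_V$ from $v$ first hits $Y$ in $\beta\setminus\{z\}$. Then $h=0$ on $\gamma$, $h=1$ on $\beta\setminus\{z\}$, and $h$ is harmonic elsewhere. By Wilson's algorithm, an edge $(z',y')\neq e$ with $z'\in\gamma$ is a collision with conditional probability $h(y')$. Let $I$ be the sum of $h(y')$ over all such edges that lie in $D^+$ and have $z'\in B(z,r)$. Then
\begin{equation}\label{eq:I}
\E[N^+\mid Y]\geq I-\E[Z\mid Y].
\end{equation}

Let $\varphi$ be the radial function that equals $1$ on $B(z,r/2)$, vanishes outside $B(z,r)$, and is linear in between, so that $\sum(\nabla\varphi)^2\leq C$. Write $\sum^+$ for a sum over the edges lying in $D^+$. If $v\in B(z,r)\setminus Y$ is incident to such an edge, then all the edges at $v$ lie in $D^+$. Summing by parts, only the vertices of $\gamma$ contribute, and we obtain
\[ {\sum}^+\nabla h\,\nabla\big(\varphi^2(h-1)\big)=\sum_{z'\in\gamma}\varphi(z')^2\sum_{y':\ z'y'\text{ lies in }D^+}h(y')\leq I.\]
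By \eqref{eq:cutoff} with $g=h-1$, the sum of $(\nabla h)^2$ over the edges lying in $D^+\cap B(z,r/2)$ is at most $2I+C$.

Any cycle $\sigma$ in $B(z,r/2)$ that surrounds $z$ separates $z$ from the circular part of the boundary of $D^+$. It therefore contains a crosscut of $D^+$ joining the two arms that bound $D^+$. This crosscut is a path along which $h$ goes from $1$ to $0$, so it contributes at least $1/|\sigma|$ to the sum. Applying \eqref{eq:cycles} to each dyadic annulus between the radii $r^{1/2}$ and $r/2$, we find that
\begin{equation}\label{eq:lower}
I\geq c\log r\qquad\text{on }\cG
\end{equation}
when $|x|$ is large.

\medskip
Substitute \eqref{eq:I} and \eqref{eq:lower} into \eqref{eq:independent} and take expectations on $\cG$. Using \eqref{eq:stray} and \eqref{eq:upper},
\[ c\log r\cdot\P(\cR\cap\cG)\leq\E[\one_\cR N^+;\cG]+\E[Z;\cG]+C\leq C.\]
Since $\cL\cap\cG\subseteq\cR$, it follows from \eqref{eq:leading} and \eqref{eq:good} that
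\[ \m(N\geq1)\leq\P(\cR\cap\cG)+\P(\cG^c)\leq\frac{C}{\log|x|}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
By Lemma~\ref{L:reduction} and Proposition~\ref{P:collisions}, both $\nu(x\in\Av)$ and $\nu(|\Av|=\infty)$ are at most $C/\log|x|$ when $|x|$ is large. Increasing $C$ gives the first bound for all $|x|\geq2$. Letting $|x|\to\infty$ in the second shows that $\Av$ is finite a.s.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:examples}]
After rescaling, all the examples satisfy (E1). In (1) and (2) the faces have diameter at most some constant $D$. The outer boundary of the union of the faces meeting $B(z,t)$ contains a cycle surrounding $z$ in $B(z,t+D+1)\setminus B(z,t)$. Taking values of $t$ spaced $D+1$ apart gives (E2).

For (3), give each dual edge length $1$ if it crosses an open edge and length $0$ otherwise. Since $1-p<1/2$, there is a $c>0$ such that the probability that some self-avoiding dual path from a given face has at least $k$ edges and length less than $ck$ is at most $Ce^{-ck}$ \cite[Proposition 5.8]{Kes86}. Thus, except with probability $Ce^{-cr}$, every dual path across $B(z,2r-3)\setminus B(z,r+3)$ has length at least $cr$. On this event, for each integer $0\leq j<cr-1$, consider the faces within distance $j$ of those meeting $B(z,r)$. The outer boundary of their union is an open cycle in the annulus, and these cycles are edge-disjoint. The diameter of a finite open cluster has an exponential tail \cite[Chapter 8]{Gri99}. The Borel--Cantelli lemma now shows that a.s., for all large $n$, these cycles exist and belong to the infinite cluster for all the annuli in (E2).
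\end{proof}

\section{Extensions}\label{S:Extensions}

\subsection{Tail estimates on $\Z^2$}
Let $u(o)$ be the number of times that $o$ topples. In finite volume this is the number of waves.

\begin{theorem}\label{T:tails}
There is a constant $C$ such that the sandpile on $\Z^2$ satisfies, for all $R\geq2$ and $k\geq1$,
\[ \nu\big(\Av\not\subseteq B(o,R)\big)\leq\frac{C}{\log R}\qquad\text{and}\qquad\nu\big(u(o)\geq k\big)\leq\frac{C}{\sqrt k}.\]
\end{theorem}

\begin{proof}
Apply \eqref{eq:radius} with $S=B(o,R)\cap\Z^2$, with $x=(\ell,0)$ for some large $\ell\leq R/4$, and with $\pi$ the straight path. In the limit, the term corresponding to $f$ is at most the probability that $f$ belongs to the UST of $\Z^2$ and that the finite component left by deleting $f$ reaches outside $S$. In that case the path in the dual tree between the two faces $p,p'$ adjacent to $f$ has diameter at least $R/2$.

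Root the dual tree at a face $q$ far from $f$. The path between $p$ and $p'$ is the union of the branch from $p$ to the path $[p',q]$ and the branch from $p'$ to the path $[p,q]$. By Wilson's algorithm and Lemma~\ref{L:Beurling}, applied to the dual lattice, each of these branches has diameter at least $R/4$ with probability at most $CR^{-a}$. Hence
\[ \nu\big(\Av\not\subseteq B(o,R)\big)\leq C/\log\ell+C\ell R^{-a}.\]
We may assume that $a\leq1$, and taking $\ell=\lfloor R^{a/2}\rfloor$ gives the first estimate.

By Lemma~\ref{L:waves}, the expected number of waves that omit $x$ is at most $\m(x\notin W)$. The forests counted here have two components and separate $o$ from $x$. By Kirchhoff's formula, their total mass is at most the effective resistance between $o$ and $x$ in $G_V$, which is at most $C\log|x|$. Markov's inequality gives
\[ \nu_V\big(u(o)\geq k\big)\leq\nu_V(x\in\Av)+\frac{C\log|x|}{k}.\]
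Take the limit in $V$ and choose $x$ with $\log|x|$ of order $\sqrt k$.
\end{proof}

We do not expect these bounds to be sharp. In particular, our argument does not give a polynomial upper bound to match the lower bound of \cite{BHJ17}.

\subsection{Reversible random graphs}
A random rooted graph $(G,\rho)$ is \textbf{reversible} if exchanging $\rho$ with the first step of a simple random walk from $\rho$ preserves the law of the doubly rooted graph. In this setting the finite avalanche property follows from an infinite collision property for the UST.

Suppose that the UST of $G$ is one-ended, and let $e$ be the first common edge of its infinite paths from $o$ and from $x$. Let $N(o,x)$ be the number of edges of $G$ that join the tree path between $o$ and $x$ to the infinite component left by deleting $e$.

\begin{theorem}\label{T:reversible}
Let $(G,\rho)$ be a reversible random rooted graph that is a.s.\ recurrent and one-ended, and add a grain at $o=\rho$. Then a.s.
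\[ \nu(|\Av|=\infty)\leq\inf_{x\neq o}\E\big[1/N(o,x)\mid G\big].\]
\end{theorem}

\begin{proof}
By a theorem of van Engelenburg and Hutchcroft \cite{vEH23}, the UST of such a graph is one-ended a.s. Specifying $e$ and the finite tree that it cuts off is a cylinder event, which determines $N(o,x)$ and, for large $V$, gives $N$ the same value in $G_V$. These events are disjoint and their probabilities sum to one. By \eqref{eq:moments}, $\m(N\geq1)$ therefore converges to $\E[1/N(o,x)\mid G]$, and the claim follows from Lemma~\ref{L:reduction}.
\end{proof}

For the trees of Remark~\ref{R:trees} we have $N(o,x)=1$, and equality holds. We have not been able to decide whether the infimum vanishes for the Uniform Infinite Planar Triangulation.

\subsection{Adding several grains}
For a vertex $v$, let $a_v\eta$ be the result of adding a grain to $\eta$ at $v$ and stabilizing. The following is the planar counterpart of a result of J\'arai and Redig \cite{JR08} for $d\geq3$.

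\begin{theorem}\label{T:addition}
On a Euclidean plane graph, the maps $a_v$ are defined $\nu$-almost everywhere, preserve $\nu$, and commute. In particular, for $\nu$-almost every $\eta$, any finite number of additional grains causes only finitely many topplings.
\end{theorem}

\begin{proof}
Theorem~\ref{T:Main} applies with any vertex $v$ in the role of $o$, so $a_v$ is defined almost everywhere. Let $g$ be a cylinder function and let $S$ be finite. On the cylinder event $\{\Av\subseteq S\}$, the function $g\circ a_v$ depends on finitely many coordinates and agrees with its analogue in $G_V$ for large $V$. The invariance of $\nu_V$ gives
\[ \Big|\int g\circ a_v\,\mathrm{d}\nu-\int g\,\mathrm{d}\nu\Big|\leq2\|g\|_\infty\,\nu(\Av\not\subseteq S),\]
and the right-hand side tends to zero as $S$ increases to $G$. Hence $a_v$ preserves $\nu$. By induction, every finite composition of these maps is defined almost everywhere and involves finitely many topplings. They commute by (S2).
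\end{proof}

\begin{thebibliography}{99}

\bibitem{AJ04} S.~R. Athreya and A.~A. J\'arai. Infinite volume limit for the stationary distribution of Abelian sandpile models. \emph{Comm. Math. Phys.}, 249:197--213, 2004.

\bibitem{BTW87} P. Bak, C. Tang, and K. Wiesenfeld. Self-organized criticality: an explanation of the $1/f$ noise. \emph{Phys. Rev. Lett.}, 59:381--384, 1987.

\bibitem{BLPS01} I. Benjamini, R. Lyons, Y. Peres, and O. Schramm. Uniform spanning forests. \emph{Ann. Probab.}, 29:1--65, 2001.

\bibitem{BHJ17} S. Bhupatiraju, J. Hanson, and A.~A. J\'arai. Inequalities for critical exponents in $d$-dimensional sandpiles. \emph{Electron. J. Probab.}, 22, 2017.

\bibitem{Dhar90} D. Dhar. Self-organized critical state of sandpile automaton models. \emph{Phys. Rev. Lett.}, 64:1613--1616, 1990.

\bibitem{vEH23} D. van Engelenburg and T. Hutchcroft. The number of ends in the uniform spanning tree in recurrent unimodular random graphs. arXiv:2301.03875, 2023.

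\bibitem{Gri99} G. Grimmett. \emph{Percolation}. Springer, second edition, 1999.

\bibitem{Hut20} T. Hutchcroft. Universality of high-dimensional spanning forests and sandpiles. \emph{Probab. Theory Related Fields}, 176:533--597, 2020.

\bibitem{HP15} T. Hutchcroft and Y. Peres. Collisions of random walks in reversible random graphs. \emph{Electron. Commun. Probab.}, 20, 2015.

\bibitem{IKP94} E.~V. Ivashkevich, D.~V. Ktitarev, and V.~B. Priezzhev. Waves of topplings in an Abelian sandpile. \emph{Physica A}, 209:347--360, 1994.

\bibitem{Jar18} A.~A. J\'arai. Sandpile models. \emph{Probab. Surv.}, 15:243--306, 2018.

\bibitem{JR08} A.~A. J\'arai and F. Redig. Infinite volume limit of the Abelian sandpile model in dimensions $d\geq3$. \emph{Probab. Theory Related Fields}, 141:181--212, 2008.

\bibitem{JW14} A.~A. J\'arai and N. Werning. Minimal configurations and sandpile measures. \emph{J. Theoret. Probab.}, 27:153--167, 2014.

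\bibitem{Kes86} H. Kesten. Aspects of first passage percolation. In \emph{\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180, pages 125--264. Springer, 1986.

\bibitem{KP04} M. Krishnapur and Y. Peres. Recurrent graphs where two independent random walks collide finitely often. \emph{Electron. Commun. Probab.}, 9:72--81, 2004.

\bibitem{LP16} R. Lyons and Y. Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{MD92} S.~N. Majumdar and D. Dhar. Equivalence between the Abelian sandpile model and the $q\to0$ limit of the Potts model. \emph{Physica A}, 185:129--145, 1992.

\bibitem{Sch00} O. Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. \emph{Israel J. Math.}, 118:221--288, 2000.

\bibitem{Wil96} D.~B. Wilson. Generating random spanning trees more quickly than the cover time. In \emph{Proceedings of the 28th ACM Symposium on the Theory of Computing}, pages 296--303, 1996.

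\end{thebibliography}
\end{document}
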